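\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Global Uniqueness of Ground States for Attractive Bose--Einstein Condensates in Rotating Anisotropic Traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a two-dimensional attractive Bose--Einstein condensate in a harmonic trap $\omega_1^2x_1^2+\omega_2^2x_2^2$ rotating at a subcritical velocity $\Omega$. In a rotating anisotropic trap the ground states are neither real nor radial, and their uniqueness has been known only in perturbative regimes. We prove that for every such trap, every subcritical $\Omega$ and every chemical potential below the linear spectrum, the least action solution of the Gross--Pitaevskii equation is unique up to a constant phase. We deduce that the mass-constrained minimizers are even and peak exactly at the center of the trap for every coupling constant $a\in(0,a^*)$, and that they are unique up to a phase for all but finitely many $a$. The proof uses a positivity which appears after a partial Fourier transform, and a coupling of Gibbs measures on a tree.
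\end{abstract}

\noindent{\it Keywords:} Bose--Einstein condensates; rotating anisotropic traps; global uniqueness; Mehler kernel; Dobrushin coupling

\section{Introduction}

A Bose--Einstein condensate is commonly set into rotation by making its harmonic trap elliptic and then turning the axes of the ellipse \cite{F}. A repulsive condensate responds by forming vortices, and may then have several ground states. An attractive condensate instead contracts, and it collapses once the attraction is too strong. Whether it has a single ground state before the collapse is a basic question. It also matters for the many-body theory, where uniqueness turns the mean-field limit into complete condensation on one wave function \cite{LNR}.

We consider the trap
\begin{equation}\label{V}
V(x)=\omega_1^2x_1^2+\omega_2^2x_2^2,\qquad \omega_1,\omega_2>0,
\end{equation}
rotating at a velocity $0\le\Omega<\Omega^*:=2\min\{\omega_1,\omega_2\}$. With $x^\perp=(-x_2,x_1)$, the one-particle Hamiltonian and its form domain are
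\[
H:=-\Delta+V(x)+i\,\Omega\,x^\perp\cdot\nabla,\qquad
\h:=\{u\in H^1(\R^2,\mathbb C):\ |x|u\in L^2\}.
\]
The Gross--Pitaevskii minimization problem with coupling constant $a>0$ is
\begin{equation}\label{eF}
e_F(a):=\inf_{u\in\h,\ \|u\|_2=1}F_a(u),\qquad F_a(u):=\langle u,Hu\rangle-\frac a2\int_{\R^2}|u|^4dx .
\end{equation}
If $u_a$ is a minimizer with Lagrange multiplier (chemical potential) $\mu$, then $U=\sqrt a\,u_a$ solves
\begin{equation}\label{GP}
-\Delta U+V(x)U+i\,\Omega\,(x^\perp\cdot\nabla U)=\mu U+|U|^2U .
\end{equation}

One may also prescribe $\mu$ in place of $a$, as in \cite{AH,LYZ}. Let $\lambda_1$ be the lowest eigenvalue of $H$. The number
\begin{equation}\label{sigma}
\sigma(\mu):=\inf_{0\ne u\in\h}\frac{\langle u,(H-\mu)u\rangle}{\|u\|_4^2}
\end{equation}
is positive exactly when $\mu<\lambda_1$. It is then attained, because $\h$ embeds compactly in $L^4$. A minimizer of \eqref{sigma}, scaled so that it solves \eqref{GP}, is called a {\bf least action solution}.

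Let $a^*=\|w\|_2^2$, where $w$ is the positive radial $H^1$ solution of $-\Delta w+w=w^3$ in $\R^2$. For the trap \eqref{V}, the theorems of Guo, Luo and Yang \cite[Theorem 1.1]{GLY} and of Guo, Luo and Peng \cite[Theorem 1.1]{GLP} give the following.

\medskip
\noindent{\bf Theorem A.} {\em Let $0<\Omega<\Omega^*$. Then $e_F(a)$ has a minimizer if and only if $a<a^*$. Moreover, there is $a_1<a^*$ such that the minimizer is unique up to a constant phase for $a_1<a<a^*$.}
\medskip

The uniqueness theorem of \cite{GLP}, which is the starting point of this paper, also covers many non-harmonic traps. It rests on the convergence of the rescaled minimizers to $w$ as $a\nearrow a^*$. The other uniqueness results that we know in the presence of rotation or a constant magnetic field are perturbative as well: see \cite{AGLM} for small mass and \cite{BNV} for weak fields. Global results are available for $\Omega=0$ and $V=|x|^2$, where the problem reduces to an ODE. In that case Hirose and Ohta \cite{HO} proved uniqueness for every $\mu$, Guo, Wang, Zeng and Zhou \cite{GWZZ} for almost every $a$, and very recently Bai \cite{Bai} for every $a$. If $\omega_1\ne\omega_2$ and $\Omega>0$, the minimizers have a nontrivial phase \cite{Guo}, so that neither ODE methods nor the maximum principle apply to \eqref{GP}.

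The purpose of this paper is to prove uniqueness in this case with no small or large parameter. Our main result is the following.

\begin{thm}\label{thm1}
Let $\omega_1,\omega_2>0$, $0\le\Omega<\Omega^*$ and $\mu<\lambda_1$. Then, up to a constant phase, \eqref{GP} has exactly one least action solution $U_\mu$. The phase can be chosen so that $U_\mu$ is positive on both coordinate axes, and then
\begin{gather}
U_\mu(-x)=U_\mu(x),\qquad U_\mu(x_1,-x_2)=\overline{U_\mu(x_1,x_2)},\label{sym}\\
|U_\mu(x)|<U_\mu(x_1,0)\ \text{ if }x_2\ne0,\qquad |U_\mu(x)|<U_\mu(0,x_2)\ \text{ if }x_1\neq0.\label{max}
\end{gather}
\end{thm}

For the constrained problem this has the following consequence.

\begin{thm}\label{thm2}
Let $\omega_1,\omega_2>0$ and $0<\Omega<\Omega^*$.
\begin{enumerate}
\item[\rm(i)] For every $a\in(0,a^*)$, each minimizer of $e_F(a)$ equals $a^{-1/2}e^{i\theta}U_\mu$, where $\theta\in\R$ and $\mu<\lambda_1$ is its multiplier. In particular it is even, it has no vortex on either axis, and its modulus attains its maximum only at the origin.
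\item[\rm(ii)] There is a finite, possibly empty, set $\mathcal Z\subset(0,a^*)$ such that for every $a\in(0,a^*)\setminus\mathcal Z$ the minimizer of $e_F(a)$ is unique up to a constant phase.
\end{enumerate}
\end{thm}

Part (i) confirms, for all $a$, the expectation in \cite[Remark 1.1(3)]{Guo} that the maximum point is exactly the origin as $a\nearrow a^*$. In part (ii) we expect that $\mathcal Z$ is empty, but we have not proved this for $\omega_1\ne\omega_2$. By part (i), it would follow from the strict monotonicity of the function $\mu\mapsto\|U_\mu\|_2^2$.

The method also applies in $\R^3$, on a smaller range of $\mu$. There we put $V=\sum_{j=1}^3\omega_j^2x_j^2$ and $x^\perp=(-x_2,x_1,0)$, and we keep the other definitions.

\begin{thm}\label{thm3}
Let $\omega_1,\omega_2,\omega_3>0$, $0\le\Omega<\Omega^*$ and $\mu\le0$. Then the least action solution of \eqref{GP} in $\R^3$ is unique up to a constant phase.
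\end{thm}

We now describe the three steps of the proof of Theorem \ref{thm1}. In the first step we pass to the Landau gauge and take the Fourier transform in $x_2$ only. This turns $H$ into a real harmonic oscillator $L$, and $|u|^2u$ into a nonlocal cubic map $\N$ which preserves positivity. Every least action solution becomes, up to a phase, a positive solution of
\begin{equation}\label{int}
f=\int_0^\infty e^{-t(L-\mu)}\N(f)\,dt .
\end{equation}
This step is a partial and gauged version of the Fourier rearrangement of Lenzmann and Sok \cite{LS}.

In the second step we restrict the integral in \eqref{int} to $t\ge\delta>0$. A positive solution then defines a Gibbs measure on the $4$-regular tree, with a time $t_e$ on each edge. Such correspondences between integral equations and measures on trees are classical; see \cite{Sp,EHR}. Given the times, the other variables are Gaussian and can be integrated out. Our key estimate, Lemma \ref{key}, implies that the conditional law of one time depends contractively on the other times, for the $L^\infty$ transport distance in a logarithmic scale. Dobrushin's coupling argument \cite{Do} then gives uniqueness. The logarithmic scale is suggested by the log-concavity of Gaussian integrals under exponential dilations \cite{CFM}.

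The contraction is lost as $\delta\searrow0$, so the third step is topological. Uniqueness for small $\delta$ forces the set of positive least action solutions to be contractible. This set is also a compact real-analytic set, and hence it is a single point.

These steps are carried out in Sections 2, 3 and 4, respectively. Theorems \ref{thm2} and \ref{thm3} are also proved in Section 4.

\section{Positivity after a partial Fourier transform}

From now on the dimension is $N\in\{2,3\}$, and $\mu<\lambda_1$. Write $x'$ for the variables other than $x_2$, put $\nu_j^2:=\omega_j^2-\Omega^2/4>0$ for $j=1,2$, and define
\begin{equation}\label{FT}
\hat u(x',k):=\frac1{\sqrt{2\pi}}\int_\R e^{-ikx_2}\,e^{i\Omega x_1x_2/2}\,u(x)\,dx_2 .
\end{equation}
For $N=2$ we have $H=-(\nabla-\frac{i\Omega}2x^\perp)^2+\nu_1^2x_1^2+\nu_2^2x_2^2$. The unitary map $u\mapsto\hat u$ therefore transforms $H$ into
\[
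-\partial_{x_1}^2-\nu_2^2\,\partial_k^2+(k-\Omega x_1)^2+\nu_1^2x_1^2 .
\]
For $N=3$ one adds $-\partial_{x_3}^2+\omega_3^2x_3^2$. The kinetic and potential parts are given by real positive definite quadratic forms. Hence there are a real invertible matrix $M$ and numbers $\beta_j>0$ such that the unitary map $(\T u)(y):=|\det M|^{1/2}\hat u(My)$ satisfies
\[
\T H\T^{-1}=L:=\sum_{j=1}^N\frac{\beta_j}2\big(-\partial_{y_j}^2+y_j^2\big).
\]
In particular $\lambda_1=\frac12\sum_j\beta_j$ is simple. Let $\phi_1>0$ be the corresponding normalized eigenfunction of $L$. Let $X$ be the space of real-valued functions in $\T\h$, with the norm $\|f\|_X=\langle f,Lf\rangle^{1/2}$. Note that $|f|\in X$ whenever $f\in\T\h$.

Let $E\subset(\R^N)^4$ be the subspace of those $(y^1,\dots,y^4)$ for which the points $My^i=(x'_i,k_i)$ satisfy
\[
x_1'=x_2'=x_3'=x_4',\qquad k_1+k_3=k_2+k_4 .
\]
We shall use three properties of $E$. Each projection $E\ni y\mapsto y^i\in\R^N$ is onto. Each $y^i$ is a linear function of the other three components. Finally, $E$ is invariant under the permutations $(12)(34)$, $(13)(24)$ and $(14)(23)$.

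For a suitable Lebesgue measure $dm$ on $E$, all $u_i\in\h$ and $f_i=\T u_i$, we have
\begin{equation}\label{quartic}
\int_{\R^N}\bar u_1u_2\bar u_3u_4\,dx=\int_E\bar f_1(y^1)f_2(y^2)\bar f_3(y^3)f_4(y^4)\,dm .
\end{equation}
Indeed, $\hat u_i(x',\cdot)\in L^1\cap L^2$ for almost every $x'$, so the convolution theorem applies in $x_2$. The same computation for the functions $|f_i|\in X$ shows that the right side converges absolutely. For $f=\T u$ define
\[
\Phi(f):=\|u\|_4^4,\qquad \N(f):=\T(|u|^2u).
\]
Since $\h\subset L^6$, \eqref{quartic} shows that $\N$ is a continuous cubic map from $X$ into the real space $L^2$. By the symmetry of $E$,
\begin{equation}\label{N}
\int_{\R^N}\varphi\,\N(f)\,dy=\int_E\varphi(y^i)\prod_{l\ne i}f(y^l)\,dm\qquad\text{for }f,\varphi\in X,\ \ 1\le i\le4 .
\end{equation}
In particular $\N(f)\ge0$ if $f\ge0$. For real $f=\T U$, equation \eqref{GP} reads
\begin{equation}\label{real}
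(L-\mu)f=\N(f).
\end{equation}
Every nonzero solution of \eqref{real} has $\Phi(f)\ge\sigma(\mu)^2$, with equality exactly for the least action solutions.

By Mehler's formula, $e^{-t(L-\mu)}$ has the positive symmetric kernel
\begin{equation}\label{Mehler}
K_t(z)=e^{\mu t}\prod_{j=1}^N(2\pi\sinh\beta_jt)^{-1/2}\,e^{-\frac12\langle z,D_tz\rangle},\qquad z=(y,y')\in\R^N\times\R^N,
\end{equation}
where
\begin{equation}\label{D}
\langle z,D_tz\rangle=\sum_{j=1}^N\Big[\coth\Big(\frac{\beta_jt}2\Big)\frac{(y_j-y_j')^2}2+\tanh\Big(\frac{\beta_jt}2\Big)\frac{(y_j+y_j')^2}2\Big].
\end{equation}

\begin{lem}\label{pos}
If $U$ is a least action solution, then $\T U=e^{i\theta}f$, where $\theta$ is constant and $f\in X$ is bounded below by a continuous positive function.
\end{lem}

\noindent{\bf Proof.} Put $g=\T U$ and $f=|g|$. We have $|\partial_jf|\le|\partial_jg|$, and $\Phi(f)\ge\Phi(g)$ by \eqref{quartic}. Since $U$ minimizes \eqref{sigma}, these are equalities, and $f$ is also a least action solution of \eqref{real}. Thus $f\ge\int_1^2e^{-t(L-\mu)}\N(f)\,dt$, and the right side is continuous and positive. It follows that $g/f\in H^1_{loc}$ and $f^2|\nabla(g/f)|^2=|\nabla g|^2-|\nabla f|^2=0$. Hence $g/f$ is constant. \qed

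\medskip
We shall also need a standard finite-dimensional reduction. Let $\Pi_n$ be the projection onto the first $n$ Hermite eigenfunctions of $L$.

\begin{lem}\label{red}
Let $I\subset(-\infty,\lambda_1)$ be a compact interval and let $R>0$. For large $n$ there is a real-analytic map $(\mu,\zeta)\mapsto\mathsf f(\mu,\zeta)\in X$, defined for $\mu$ near $I$ and $\zeta\in\Pi_nX$ with $\|\zeta\|_X<R$, such that $\Pi_n\mathsf f(\mu,\zeta)=\zeta$ and:
\begin{enumerate}
\item[\rm(i)] every solution $f$ of \eqref{real} with $\|f\|_X<R$ equals $\mathsf f(\mu,\Pi_nf)$;
\item[\rm(ii)] $\mathsf f(\mu,\zeta)$ solves \eqref{real} if and only if $\mathcal G(\mu,\zeta):=(L-\mu)\zeta-\Pi_n\N(\mathsf f(\mu,\zeta))=0$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.} The norm of $(1-\Pi_n)(L-\mu)^{-1}:L^2\to X$ tends to $0$ as $n\to\infty$, uniformly for $\mu$ near $I$. For large $n$, the map $h\mapsto(1-\Pi_n)(L-\mu)^{-1}\N(\zeta+h)$ is therefore a contraction from the closed ball of radius $R$ in $(1-\Pi_n)X$ into the ball of radius $R/2$. Its fixed point $h(\mu,\zeta)$ is analytic by the implicit function theorem, and we take $\mathsf f=\zeta+h$. \qed

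\section{Analysis of the regularized problem \eqref{reg}}

In this section we fix $\delta>0$ and assume that
\begin{equation}\label{range}
N=2\ \text{ and }\ \mu<\lambda_1,\qquad\text{or}\qquad N=3\ \text{ and }\ \mu\le0 .
\end{equation}
Our aim is the following uniqueness result, which concerns all nonnegative solutions.

\begin{prop}\label{prop}
There is at most one $f\in X$ with $f\ge0$, $f\not\equiv0$ and
\begin{equation}\label{reg}
f=\int_\delta^\infty e^{-t(L-\mu)}\N(f)\,dt .
\end{equation}
\end{prop}

We begin with the key estimate, which is finite-dimensional. Let $\mathcal S$ be the set of positive definite symmetric matrices on $\R^N\times\R^N$ that are block diagonal. For $S\in\mathcal S$, let $\rho_S$ be the probability density on $[\delta,\infty)$ proportional to
\begin{equation}\label{p}
p_S(t):=\int_{\R^{2N}}K_t(z)e^{-\frac12\langle z,Sz\rangle}dz=(2\pi)^{N/2}e^{\mu t}\prod_{j=1}^N(\sinh\beta_jt)^{-1/2}\,\det(D_t+S)^{-1/2}.
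\end{equation}
It decays like $e^{-(\lambda_1-\mu)t}$. Let $\tau_S:(0,1)\to(\delta,\infty)$ be the inverse of its distribution function.

\begin{lem}\label{key}
If $S,S'\in\mathcal S$ and $e^{-r}S\le S'\le e^rS$, then
\[
|\log\tau_S(\xi)-\log\tau_{S'}(\xi)|\le r\qquad\text{for all }\xi\in(0,1).
\]
\end{lem}

\noindent{\bf Proof.} We use the orthonormal coordinates $(y_j\mp y_j')/\sqrt2$, labelled by $\alpha=(j,\pm)$. By \eqref{D}, $D=D_t$ is diagonal in these coordinates, and its entries satisfy
\[
\partial_tD_{\alpha\alpha}=-\epsilon_\alpha\gamma_\alpha D_{\alpha\alpha},\qquad \epsilon_{(j,\pm)}:=\pm1,\qquad 0<\gamma_{(j,\pm)}:=\frac{\beta_j}{\sinh\beta_jt}\le\frac1t .
\]
For $S\in\mathcal S$ and $t>0$ put $C:=(D+S)^{-1}$ and $Y:=D^{1/2}CD^{1/2}$. Then $0<Y<1$, and
\begin{equation}\label{Y}
D^{1/2}CSCD^{1/2}=Y-Y^2,\qquad
\partial_tY_{\alpha\alpha}=-\epsilon_\alpha\gamma_\alpha Y_{\alpha\alpha}+\sum_{\alpha'}\epsilon_{\alpha'}\gamma_{\alpha'}Y_{\alpha\alpha'}^2 .
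\end{equation}
Define
\[
q_j:=1-Y_{(j,+)(j,+)}+Y_{(j,-)(j,-)}\in(0,2),\qquad
v(t):=\frac12\sum_\alpha\epsilon_\alpha Y_{\alpha\alpha}=\frac12\sum_{j=1}^N(1-q_j).
\]

\noindent{\em Step 1. The function $v$ is nonincreasing and nonnegative.} By \eqref{Y},
\begin{equation}\label{v}
-2\,\partial_tv=\sum_\alpha\gamma_\alpha Y_{\alpha\alpha}-\sum_{\alpha,\alpha'}\epsilon_\alpha\epsilon_{\alpha'}\gamma_{\alpha'}Y_{\alpha\alpha'}^2\ \ge\ \sum_\alpha\gamma_\alpha(Y-Y^2)_{\alpha\alpha}\ \ge0 .
\end{equation}
As $t\to\infty$ we have $Y\to(1+S)^{-1}$, which is block diagonal in $(y,y')$. The matrix $\operatorname{diag}(\epsilon_\alpha)$ represents the map $(y,y')\mapsto(-y',-y)$, whose diagonal blocks vanish. Hence $v(\infty)=0$, and $v\ge0$.

\medskip
\noindent{\em Step 2. For each $j$, with $s=\beta_jt$, the function
\[
m_j:=\tanh\frac s2-q_j\Big(\frac1s-\frac1{\sinh s}\Big)
\]
is nondecreasing and nonnegative.} Since $Y^2\le Y$, we have $\sum_{\alpha'\ne\alpha}Y_{\alpha\alpha'}^2\le Y_{\alpha\alpha}(1-Y_{\alpha\alpha})$. Thus \eqref{Y} gives
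\[
|\partial_tY_{\alpha\alpha}|\le\Big(\gamma_\alpha+\frac1t\Big)Y_{\alpha\alpha}(1-Y_{\alpha\alpha}).
\]
The two numbers $1-Y_{(j,+)(j,+)}$ and $Y_{(j,-)(j,-)}$ have sum $q=q_j$. The concavity of $x(1-x)$ therefore yields
\[
\frac{dq}{ds}\le\Big(\frac1s+\frac1{\sinh s}\Big)\Big(q-\frac{q^2}2\Big).
\]
Consequently,
\begin{align*}
\frac{dm_j}{ds}&\ge\frac1{1+\cosh s}-q\Big(\frac{\cosh s}{\sinh^2s}-\frac1{s^2}\Big)-\Big(q-\frac{q^2}2\Big)\Big(\frac1{s^2}-\frac1{\sinh^2s}\Big)\\
&=\frac{1-q}{1+\cosh s}+\frac{q^2}2\Big(\frac1{s^2}-\frac1{\sinh^2s}\Big).
\end{align*}
From $s^2\le2(\cosh s-1)$ we get $\frac1{s^2}-\frac1{\sinh^2s}\ge\frac1{2(1+\cosh s)}$. Hence
\[
\frac{dm_j}{ds}\ge\frac{(1-q/2)^2}{1+\cosh s}\ge0 .
\]
Finally $m_j\to0$ as $s\to0$, because $q$ is bounded.

\medskip
\noindent{\em Step 3. With $\rho=\rho_S$ and $\bar v:=\int_\delta^\infty v\rho\,dt\ge0$, we have}
\begin{equation}\label{flux}
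\int_\delta^t(v-\bar v)\rho\,dt'\le t\rho(t)\qquad\text{for all }t\ge\delta .
\end{equation}
Let $W(t)$ be the right side minus the left side. Then $W(\delta)>0$ and $W(\infty)=0$. By \eqref{p},
\[
\partial_t\log\rho=\mu+\sum_{j=1}^N\frac{\beta_j}2\Big(-\coth\beta_jt+\frac{1-q_j}{\sinh\beta_jt}\Big),
\]
and therefore
\begin{equation}\label{W}
\frac{\partial_tW}{\rho}=1+t\,\partial_t\log\rho-v+\bar v=\Big(1-\frac N2+\bar v\Big)+t\Big(\mu-\sum_{j=1}^N\frac{\beta_j}2m_j\Big).
\end{equation}
If $N=2$, the right side divided by $t$ is nonincreasing, by Steps 1 and 2. If $N=3$ and $\mu\le0$, the right side itself is nonincreasing. In both cases $\partial_tW$ cannot pass from a negative to a positive value. Hence $W\ge\min\{W(\delta),W(\infty)\}=0$.

\medskip
\noindent{\em Step 4. Conclusion.} Join $S$ to $S'$ by the path
\[
S_\theta:=S^{1/2}(S^{-1/2}S'S^{-1/2})^\theta S^{1/2}\in\mathcal S,\qquad0\le\theta\le1 .
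\]
Its derivative $\dot S=\partial_\theta S_\theta$ satisfies $-rS_\theta\le\dot S\le rS_\theta$. We now use the notation above for the matrix $S_\theta$. We have $\partial_\theta\log p_{S_\theta}=-b$, where $b(t):=\frac12\tr(C\dot S)$ is bounded. By \eqref{Y} and \eqref{v},
\[
|\partial_tb|=\frac12\Big|\sum_\alpha\epsilon_\alpha\gamma_\alpha(D^{1/2}C\dot SCD^{1/2})_{\alpha\alpha}\Big|
\le\frac r2\sum_\alpha\gamma_\alpha(Y-Y^2)_{\alpha\alpha}\le-r\,\partial_tv .
\]
Thus $|b(t_1)-b(t_2)|\le r(v(t_1)-v(t_2))$ for $t_1<t_2$. By \eqref{flux}, the distribution function $P(\theta,t):=\int_\delta^t\rho_{S_\theta}$ satisfies
\[
|\partial_\theta P|=\Big|\int_\delta^t\!\int_t^\infty\big(b(t_1)-b(t_2)\big)\rho(t_1)\rho(t_2)\,dt_2\,dt_1\Big|
\le r\int_\delta^t(v-\bar v)\rho\,dt'\le r\,t\,\partial_tP .
\]
Differentiating $P(\theta,\tau_{S_\theta}(\xi))=\xi$ gives $|\partial_\theta\log\tau_{S_\theta}(\xi)|\le r$, and the lemma follows. \qed

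\medskip
We next attach a probability measure to each solution of \eqref{reg}. Let $\Gamma$ be the group generated by $s_1,\dots,s_4$ with the only relations $s_i^2=o$, where $o$ is the identity. Its Cayley graph, with edges $\{g,gs_i\}$, is the $4$-regular tree, and $\Gamma$ acts on it by left multiplication. A configuration consists of a time $t_e\in[\delta,\infty)$ for each edge $e$ and a vector $y(g)=(y^1(g),\dots,y^4(g))\in E$ for each vertex $g$. We write $\bt=(t_e)$, $\by=(y(g))$, and
\[
y_e:=\big(y^i(g),y^i(gs_i)\big)\in\R^N\times\R^N\qquad\text{for }e=\{g,gs_i\}.
\]
The order of the two entries plays no role, since $K_t$ is symmetric.

Let $f$ be as in Proposition \ref{prop}. By \eqref{reg}, $f$ is a positive Schwartz function. For a finite connected set $\Lambda\subset\Gamma$, consider the measure
\begin{equation}\label{Gibbs}
\frac1{\Phi(f)}\ \prod_{e\subset\Lambda}K_{t_e}(y_e)\prod_{\substack{g\in\Lambda,\ 1\le i\le4\\ gs_i\notin\Lambda}}f\big(y^i(g)\big)\ \prod_{e\subset\Lambda}dt_e\prod_{g\in\Lambda}dm(y(g)).
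\end{equation}
It has total mass one when $\Lambda$ is a single vertex. By \eqref{N} and \eqref{reg}, integrating out a leaf of $\Lambda$ together with its edge gives the measure \eqref{Gibbs} of the smaller set. Kolmogorov's theorem thus provides a $\Gamma$-invariant probability measure $\mathbb P_f$ on configurations with the marginals \eqref{Gibbs}.

Under $\mathbb P_f$, the vector $y^i(g)$ has density $f\N(f)/\Phi(f)$, so it has a finite second moment. The pair $(t_e,y_e)$ has density $\Phi(f)^{-1}\N(f)(y)K_t(y,y')\N(f)(y')$. Hence $\mathbb P_f$ determines $\N(f)$, and then $f$, up to a positive factor. That factor is fixed by \eqref{reg}, so
\begin{equation}\label{det}
\mathbb P_f=\mathbb P_{f'}\quad\text{implies}\quad f=f'.
\end{equation}

Put $\beta:=\min_j\beta_j$ and $c:=\tanh(\beta\delta/2)\in(0,1)$, so that $c\le D_t\le c^{-1}$ for $t\ge\delta$. Define the self-adjoint operator $Q=Q(\bt)$ on $\ell^2(\Gamma;E)$ by
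\[
\langle\eta,Q\eta\rangle:=\sum_e\langle\eta_e,D_{t_e}\eta_e\rangle .
\]
Then $c\le Q\le c^{-1}$. Since $Q$ couples only neighboring vertices, it also acts on arbitrary fields $\Gamma\to E$.

\begin{lem}\label{gauss}
Under $\mathbb P_f$ and conditionally on $\bt$, the field $\by$ is centered Gaussian with covariance $Q(\bt)^{-1}$. In particular, the law of $\bt$ determines $\mathbb P_f$.
\end{lem}

\noindent{\bf Proof.} Let $\Lambda$ be finite, and let $Q_\Lambda$ be the corresponding block of $Q$. By \eqref{Gibbs}, given $\bt$ and the values of $\by$ outside $\Lambda$, the vector $y_\Lambda$ has a density proportional to $\exp(-\frac12\langle y_\Lambda,Q_\Lambda y_\Lambda\rangle-\langle y_\Lambda,h\rangle)$. Here $h$ is the contribution of the outside values to $(Q\by)_\Lambda=Q_\Lambda y_\Lambda+h$. So $(Q\by)_\Lambda$ is centered Gaussian with covariance $Q_\Lambda$, whatever the value of $h$. Hence, given $\bt$, the field $Q\by$ is centered Gaussian with covariance $Q$.

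Put $A:=1-cQ$, so that $0\le A\le1-c^2$. For every $n$,
\begin{equation}\label{Neu}
\by=c\sum_{l=0}^{n-1}A^l\,Q\by+A^n\by .
\end{equation}
Given $\bt$, the sum is centered Gaussian with covariance $(1-A^n)^2Q^{-1}$, which tends to $Q^{-1}$. It remains to show that the last term tends to zero.

Let $\eta$ be a random field such that the law of $(\bt,\eta)$ is $\Gamma$-invariant, and let $e_i=\{o,s_i\}$. Let $\chi_i\in\R^N$ be the entry of $(1-cD_{t_{e_i}})\eta_{e_i}$ that belongs to the vertex $o$. Then $(A\eta)(o)$ is the orthogonal projection of $(\chi_1,\dots,\chi_4)$ onto $E$. Left multiplication by $s_i$ exchanges the two ends of $e_i$, so invariance gives
\[
\mathbb E|(A\eta)(o)|^2\le\sum_{i=1}^4\mathbb E|\chi_i|^2=\frac12\sum_{i=1}^4\mathbb E\big|(1-cD_{t_{e_i}})\eta_{e_i}\big|^2\le(1-c^2)^2\,\mathbb E|\eta(o)|^2 .
\]
Applying this to $\eta=\by,A\by,A^2\by,\dots$, we see that $(A^n\by)(g)\to0$ in $L^2(\mathbb P_f)$ for every $g$. The lemma now follows from \eqref{Neu}. \qed

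\medskip
For an edge $e$, define the symmetric matrix $S_e=S_e(\bt)$ on $\R^N\times\R^N$ by
\begin{equation}\label{Se}
\langle z,S_ez\rangle:=\inf\Big\{\sum_{e'\ne e}\langle\eta_{e'},D_{t_{e'}}\eta_{e'}\rangle:\ \eta\in\ell^2(\Gamma;E),\ \eta_e=z\Big\}.
\end{equation}
It is a measurable function of the times other than $t_e$, and this function does not depend on $f$. It is block diagonal because removing $e$ disconnects the tree. It is positive definite because, on $E$, each component is a linear function of the other three. Thus $S_e\in\mathcal S$.

\begin{lem}\label{cond}
Under $\mathbb P_f$ and conditionally on $(t_{e'})_{e'\ne e}$, the time $t_e$ has density $\rho_{S_e}$.
\end{lem}

\noindent{\bf Proof.} Condition on the other times, and let $\vartheta$ be the law of $t_e$. By Lemma \ref{gauss}, given also $t_e=t$, the vector $y_e$ is centered Gaussian. Its inverse covariance is the quadratic form $z\mapsto\inf\{\langle\eta,Q\eta\rangle:\eta_e=z\}$, that is, $D_t+S_e$. The joint law of $(t_e,y_e)$ is therefore
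\[
p_{S_e}(t)^{-1}K_t(z)\,e^{-\frac12\langle z,S_ez\rangle}\,\vartheta(dt)\,dz .
\]
So the law of $t_e$ given $y_e=z$ is proportional to $K_t(z)\,\vartheta(dt)/p_{S_e}(t)$. By \eqref{Gibbs} it is also proportional to $K_t(z)\,dt$. Hence $\vartheta(dt)$ is proportional to $p_{S_e}(t)\,dt$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop}.} On $[\delta,\infty)$ we use the metric
\[
d(t,t'):=\max_j\Big|\log\tanh\frac{\beta_jt}2-\log\tanh\frac{\beta_jt'}2\Big| .
\]
It induces the usual topology, is bounded by $\log(1/c)$, and satisfies
\begin{equation}\label{kappa}
d(t,t')\le\kappa\,|\log t-\log t'|,\qquad\kappa:=\frac{\beta\delta}{\sinh\beta\delta}<1 .
\end{equation}
Let $f$ and $f'$ be two solutions, and let $\pi$ and $\pi'$ be the laws of $\bt$ under $\mathbb P_f$ and $\mathbb P_{f'}$. Call a coupling $(\bt,\bt')$ of $\pi$ and $\pi'$ {\em $r$-close} if almost surely $d(t_e,t_e')\le r$ for all $e$. Every coupling is $\log(1/c)$-close. We claim that an $r$-close coupling can be changed into a $\kappa r$-close one.

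For an $r$-close coupling, \eqref{D} and \eqref{Se} give $\exp(-r)S_e(\bt)\le S_e(\bt')\le\exp(r)S_e(\bt)$ for every edge. Fix an edge $e$, take an independent uniform variable $\xi\in(0,1)$, and replace $(t_e,t_e')$ by
\[
\big(\tau_{S_e(\bt)}(\xi),\ \tau_{S_e(\bt')}(\xi)\big).
\]
By Lemma \ref{cond}, the result is again a coupling of $\pi$ and $\pi'$. By Lemma \ref{key} and \eqref{kappa}, the two new times are at distance at most $\kappa r$. In particular the coupling is still $r$-close. Now enumerate the edges and perform this operation once at each edge, in order. Any finite set of coordinates is unchanged after finitely many operations. The limit is thus a coupling of $\pi$ and $\pi'$, and it is $\kappa r$-close.

By iteration there are $r$-close couplings for every $r>0$. Hence $\pi$ and $\pi'$ have the same finite-dimensional marginals, so $\pi=\pi'$. Lemma \ref{gauss} and \eqref{det} give $f=f'$. \qed

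\section{Proofs of the main theorems}

We use two classical facts from real-analytic geometry.
\begin{enumerate}
\item[(G1)] Let $Z\ne\emptyset$ be the common zero set of finitely many real-analytic functions on an open subset of $\R^n$, and suppose that $Z$ is compact. Then $Z$ is homeomorphic to a finite polyhedron \cite{Lo}, and $H_k(Z;\mathbb Z/2)\ne0$ for $k=\dim Z$ \cite{BH}. In particular $Z$ is an absolute neighborhood retract, and it is a single point if it is contractible.
\item[(G2)] Let $\mathcal D$ be a real function on a compact interval which is definable in the o-minimal structure $\R_{\rm an}$. This means that its graph is described by a first-order formula in polynomials and analytic functions restricted to compact boxes. Then, after finitely many points are removed, on each remaining interval $\mathcal D$ is $C^2$ and $\mathcal D''$ is positive, negative or identically zero \cite{DM}.
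\end{enumerate}

\noindent{\bf Proof of Theorems \ref{thm1} and \ref{thm3}.} Assume \eqref{range}. Let $\mathcal M\subset X$ be the set of positive least action solutions of \eqref{real}. By Lemma \ref{pos}, uniqueness means that $\mathcal M$ is a single point. On the real space $L^2$ define, for $\delta\ge0$,
\[
B_\delta:=e^{-\delta(L-\mu)/2}(L-\mu)^{-1/2},\qquad J_\delta(\varphi):=\Phi(B_\delta\varphi),\qquad
\mathcal P:=\{\varphi\ge0:\ \|\varphi\|_2=1\}.
\]
The operator $B_\delta$ is injective. It preserves positivity, being a positive superposition of the operators $e^{-t(L-\mu)}$. The operator $\T^{-1}B_0:L^2\to L^4$ is compact, and the self-adjoint contractions $e^{-\delta(L-\mu)/2}$ tend strongly to the identity. Hence $\T^{-1}B_\delta\to\T^{-1}B_0$ in norm as $\delta\searrow0$. It follows that each $J_\delta$ is convex, homogeneous of degree four and weakly sequentially continuous, and that $J_\delta\to J_0$ uniformly on $\mathcal P$. Every maximizing sequence for $J_\delta$ on $\mathcal P$ has a strongly convergent subsequence, since by homogeneity its weak limit points have norm one.

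Let $\K$ be the compact set of maximizers of $J_0$ on $\mathcal P$. By Lemma \ref{pos}, the maximum is $J^*:=\sigma(\mu)^{-2}$, and $\varphi\mapsto\sigma(\mu)B_0\varphi$ is a homeomorphism from $\K$ onto $\mathcal M$. Here we use that $B_0^{-1}f=B_0\N(f)\ge0$ for $f\in\mathcal M$. We proceed in four steps.

\medskip
\noindent{\em Step 1. The set $\K$ is homeomorphic to a compact real-analytic set.} Apply Lemma \ref{red} with $\mu\in I$ and $R>\max_{\mathcal M}\|f\|_X$. By Lemma \ref{pos}, a real least action solution is either positive or negative. Therefore $\Pi_n$ maps $\mathcal M$ homeomorphically onto the set
\[
\big\{\zeta:\ \mathcal G(\mu,\zeta)=0,\ \ \Phi(\mathsf f(\mu,\zeta))=\sigma(\mu)^2\big\}
\]
inside the open set $\{\|\zeta\|_X<R,\ \langle\zeta,\phi_1\rangle>0\}$. This is a set of the kind considered in (G1).

\medskip
\noindent{\em Step 2. A convergent iteration for $\delta>0$.} For $\varphi\in\mathcal P$ put
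\[
G(\varphi):=\tfrac14\nabla J_\delta(\varphi)=B_\delta\N(B_\delta\varphi),\qquad\Psi(\varphi):=\frac{G(\varphi)}{\|G(\varphi)\|_2}.
\]
Since $\|G(\varphi)\|_2\ge\langle G(\varphi),\varphi\rangle=J_\delta(\varphi)>0$, the map $\Psi:\mathcal P\to\mathcal P$ is well defined and continuous. For $0\le s\le1$ let $\varphi_s:=(1-s)\varphi+s\Psi(\varphi)$, so that $0<\|\varphi_s\|_2\le1$. We have $\langle\Psi(\varphi),\Psi(\varphi)-\varphi\rangle=\frac12\|\Psi(\varphi)-\varphi\|_2^2$. Homogeneity and convexity thus give
\begin{equation}\label{ascent}
J_\delta\Big(\frac{\varphi_s}{\|\varphi_s\|_2}\Big)\ge J_\delta(\varphi)+4s\langle G(\varphi),\Psi(\varphi)-\varphi\rangle\ge J_\delta(\varphi)\Big(1+2s\|\Psi(\varphi)-\varphi\|_2^2\Big).
\end{equation}
In particular every maximizer of $J_\delta$ on $\mathcal P$ is a fixed point of $\Psi$. If $\varphi$ is a fixed point, then $G(\varphi)=J_\delta(\varphi)\varphi$, and $f=J_\delta(\varphi)^{-1/2}B_\delta\varphi$ solves \eqref{reg}. By Proposition \ref{prop}, $\Psi$ has exactly one fixed point $\varphi_*$, which is then the only maximizer of $J_\delta$ on $\mathcal P$.

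Let $\varphi\in\mathcal P$. By \eqref{ascent}, the bounded sequence $J_\delta(\Psi^l\varphi)$ is nondecreasing, and $\|\Psi^{l+1}\varphi-\Psi^l\varphi\|_2\to0$. The sequence $\Psi^l\varphi$ is precompact, because $G(\mathcal P)$ is precompact and $\|G(\Psi^l\varphi)\|_2\ge J_\delta(\varphi)$. Its limit points are fixed points, so $\Psi^l\varphi\to\varphi_*$. By Dini's theorem, $J_\delta\circ\Psi^l\to J_\delta(\varphi_*)$ uniformly on $\K$. Every maximizing sequence converges to $\varphi_*$, and hence
\begin{equation}\label{unif}
\Psi^l\to\varphi_*\quad\text{uniformly on }\K\ \text{ as }l\to\infty .
\end{equation}

\noindent{\em Step 3. The set $\K$ is a single point.} By Step 1 and (G1), there are an open set $\mathcal O\subset L^2$ containing $\K$ and a retraction $\mathcal O\to\K$. By the compactness of maximizing sequences, there is $\varepsilon>0$ such that $\{\varphi\in\mathcal P:J_0(\varphi)\ge J^*-2\varepsilon\}\subset\mathcal O$. Fix $\delta>0$ with $|J_\delta-J_0|\le\varepsilon$ on $\mathcal P$. Then
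\[
\K\subset\mathcal L:=\{\varphi\in\mathcal P:\ J_\delta(\varphi)\ge J^*-\varepsilon\}\subset\mathcal O,\qquad\varphi_*\in\mathcal L .
\]
By \eqref{ascent}, $\Psi$ maps $\mathcal L$ into itself and is homotopic to the identity of $\mathcal L$. So the inclusion $\K\to\mathcal O$ is homotopic to $\Psi^l|_\K$ for every $l$. For large $l$, \eqref{unif} shows that $\Psi^l(\K)$ lies in a ball around $\varphi_*$ which is contained in $\mathcal O$. The inclusion is thus homotopic in $\mathcal O$ to a constant map. Composing with the retraction, we find that $\K$ is contractible, and by (G1) it is a single point. This proves Theorem \ref{thm3} and the uniqueness in Theorem \ref{thm1}.

\medskip
\noindent{\em Step 4. Proof of \eqref{sym} and \eqref{max}.} Let $N=2$ and $U_\mu:=\T^{-1}f$, where $\mathcal M=\{f\}$. By elliptic regularity $U_\mu$ is continuous. For almost every $x_1$ and all $x_2$,
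\[
U_\mu(x)=\frac{e^{-i\Omega x_1x_2/2}}{\sqrt{2\pi}}\int_\R e^{ikx_2}\,\hat U_\mu(x_1,k)\,dk .
\]
By Lemma \ref{pos}, for $x_1$ in a bounded set we have $\hat U_\mu(x_1,k)\ge c_0\mathbf 1_{[-1,1]}(k)$ with some $c_0>0$. Hence $U_\mu(x_1,0)$ is real, and
\[
U_\mu(x_1,0)-|U_\mu(x)|\ge\frac{2c_0}{\sqrt{2\pi}}\Big(1-\Big|\frac{\sin x_2}{x_2}\Big|\Big)>0\qquad\text{for }x_2\ne0 .
\]
By continuity this holds for every $x_1$. It gives the first inequality in \eqref{max} and the positivity on the $x_1$-axis. Rotating $U_\mu$ by $\pi/2$ gives a least action solution for the trap with $\omega_1$ and $\omega_2$ exchanged, and this solution is positive at the origin. Applying the same result to it gives the statements about the $x_2$-axis. Finally, $U_\mu(-x)$ and $\overline{U_\mu(x_1,-x_2)}$ are least action solutions with the same positive value at the origin as $U_\mu$, so \eqref{sym} follows from uniqueness. \qed

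\medskip
\noindent{\bf Proof of Theorem \ref{thm2}.} We divide the proof into three steps.

\medskip
\noindent{\em Step 1. Minimizers are least action solutions.} This relation between energy and action is known in related settings \cite{DST}, and we give the short argument. Let $u_a$ be a minimizer, with multiplier $\mu_a=e_F(a)-\frac a2\|u_a\|_4^4$. The diamagnetic inequality and the sharp Gagliardo--Nirenberg inequality \cite{W} give $\langle u,Hu\rangle\ge\|\nabla|u|\|_2^2\ge\frac{a^*}2\|u\|_4^4$ for $\|u\|_2=1$. Using also the trial function $\T^{-1}\phi_1$, we obtain
\begin{equation}\label{bounds}
\frac{a^*-a}2\|u_a\|_4^4\le e_F(a)\le\lambda_1-\frac a2\Phi(\phi_1),\qquad
-\frac{a\lambda_1}{a^*-a}\le\mu_a\le\lambda_1-\frac a2\Phi(\phi_1).
\end{equation}
For every $\mu<\lambda_1$ and every $u\in\h$ with $\|u\|_2=1$,
\[
\ell_a(\mu):=a\big(e_F(a)-\mu\big)\le a\langle u,(H-\mu)u\rangle-\frac{a^2}2\|u\|_4^4\le\frac{\langle u,(H-\mu)u\rangle^2}{2\|u\|_4^4}.
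\]
Both inequalities are equalities for $(\mu,u)=(\mu_a,u_a)$. Hence $u_a$ minimizes \eqref{sigma} at $\mu=\mu_a$, and part (i) follows from Theorem \ref{thm1}. With $\mathcal D:=\sigma^2/2$, we have also shown that
\begin{equation}\label{support}
\ell_a\le\mathcal D\ \text{ on }(-\infty,\lambda_1),\qquad\ell_a(\mu_a)=\mathcal D(\mu_a).
\end{equation}

Let $\mathcal Z$ be the set of those $a\in(0,a^*)$ for which the minimizer is not unique up to a phase.

\medskip
\noindent{\em Step 2. The set $\mathcal Z$ lies in a compact subset of $(0,a^*)$.} Near $a^*$ this is Theorem A. For small $a$, choose the phase of $u_a$ so that $f_a:=\T u_a>0$. By \eqref{bounds}, $\langle f_a,Lf_a\rangle\to\lambda_1$ and $\mu_a\to\lambda_1$ as $a\searrow0$, so $f_a\to\phi_1$ in $X$, for any choice of the minimizers. The pair $(f_a,\mu_a)$ solves
\[
(L-\mu)f=a\N(f),\qquad\|f\|_2^2=1 .
\]
Since $\lambda_1$ is simple, the linearization of this system in $(f,\mu)$ at $(f,\mu,a)=(\phi_1,\lambda_1,0)$ is an isomorphism $X\times\R\to X^*\times\R$. The implicit function theorem gives uniqueness for small $a$.

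\medskip
\noindent{\em Step 3. The set $\mathcal Z$ is finite.} By part (i), for each $a\in\mathcal Z$ there are two minimizers with multipliers $\mu_a^-<\mu_a^+$. By Step 2 and \eqref{bounds}, all the intervals $I_a:=[\mu_a^-,\mu_a^+]$ lie in one compact interval $I\subset(-\infty,\lambda_1)$. If $a<a'$ belong to $\mathcal Z$, then $\ell_a-\ell_{a'}$ is strictly increasing. By \eqref{support} it is nonnegative at $\mu_a^-$ and nonpositive at $\mu_{a'}^+$. Hence $\mu_{a'}^+\le\mu_a^-$, and each point of $I$ lies in at most two of the intervals $I_a$.

The least action solutions with $\mu\in I$ satisfy $\|f\|_X\le R/2$ for some $R$. By Lemma \ref{red},
\[
2\mathcal D(\mu)=\min\big\{\Phi(\mathsf f(\mu,\zeta)):\ \|\zeta\|_X\le R/2,\ \ \mathcal G(\mu,\zeta)=0,\ \ \Phi(\mathsf f(\mu,\zeta))>0\big\},\qquad\mu\in I .
\]
Thus $\mathcal D|_I$ is definable in $\R_{\rm an}$, and (G2) divides $I$ into finitely many points and open intervals. Only finitely many $I_a$ contain one of these points. If $I_a$ lies in one of the open intervals, then $\ell_a$ touches $\mathcal D$ from below at two points of that interval. This excludes $\mathcal D''>0$ and $\mathcal D''<0$, so $\mathcal D$ is affine there with slope $-a$. Each open interval therefore accounts for at most one value of $a$. Hence $\mathcal Z$ is finite, and Theorem \ref{thm2} is proved. \qed

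\end{document}
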